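\documentclass{amsart}
\usepackage{amssymb}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Qb}{\overline{\mathbb{Q}}_p}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\Aff}{\mathbb{A}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\fV}{\mathfrak{V}}
\newcommand{\fS}{\mathfrak{S}}
\newcommand{\Fb}{\bar{F}}
\newcommand{\xb}{\bar{x}}
\newcommand{\an}{\textup{an}}
\newcommand{\dlog}{\operatorname{dlog}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\CH}{\operatorname{CH}}
\newcommand{\cl}{\operatorname{cl}}
\newcommand{\spf}{\operatorname{Spf}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
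\numberwithin{equation}{section}

\begin{document}
\title[Coleman integration and the Tate conjecture]{Coleman integration of
higher forms and the Tate conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

The Poincar\'e lemma is false on $p$-adic analytic spaces, and Coleman
integration repairs it in degree one by enlarging the supply of functions.
Coleman carried this out on curves~\cite{Col82,CdS88}. In arbitrary
dimension it was done by Besser~\cite{Bes02} in the case of good reduction,
by Vologodsky~\cite{Vol03} for algebraic varieties, and by
Berkovich~\cite{Ber07}, who attached to every smooth analytic space an
\'etale sheaf $\cS$ of iterated integrals. One obtains a complex
\begin{equation}\label{complex}
  \cS \to \cS\otimes\Omega^1 \to \cS\otimes\Omega^2 \to \cdots\;,
\end{equation}
and the central result of both Besser~\cite[Theorem 4.15]{Bes02} and
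Berkovich~\cite[Theorem 1.6.1]{Ber07} is exactness at the one-forms.
Exactness in higher degrees is among the questions raised in the
introduction to~\cite{Ber07}.

This question looks like a local problem of analysis in characteristic $0$.
We show that it contains the main conjectures on algebraic cycles in
characteristic $p$. Extending Berkovich's theorem to closed analytic forms of
all degrees is \emph{equivalent} to the conjectures of Tate and Beilinson
over finite fields. Already the case of two-forms on surfaces implies the
conjecture of Birch and Swinnerton-Dyer over function fields.

The reason can be explained quickly. There is an obvious way to integrate a
product of closed one-forms, namely
\begin{equation*}
  \alpha_1\wedge\cdots\wedge\alpha_i
  = d\Bigl(\bigl({\textstyle\int}\alpha_1\bigr)\cdot
    \alpha_2\wedge\cdots\wedge\alpha_i\Bigr)\;.
\end{equation*}
For cohomology classes of the lowest Frobenius weight we will see that there
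is no other way, however many times one iterates the integrals. Now
one-forms come from semi-abelian varieties. The Poincar\'e lemma therefore
asks that the cohomology of any variety be generically induced from
semi-abelian varieties, and only algebraic cycles can induce it. Over the
complex numbers this is impossible for a general surface of large
degree~\cite[\S7]{Del72}. But the local cohomology of a $p$-adic space is
that of its reductions. Over a finite field the Honda--Tate theorem provides
abelian varieties with any required Frobenius eigenvalue, and all that is
missing is the cycles.

Here are the precise results. Let $\cS^1\subset\cS$ be the module generated
by the primitives of closed analytic one-forms. Theorem~\ref{main} says that
the following three statements are equivalent.
\begin{enumerate}
\item Smooth projective varieties over finite fields of characteristic $p$
  satisfy the Tate conjecture, and on them rational and numerical
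  equivalence agree up to torsion.
\item On every smooth $p$-adic analytic space, a closed analytic form of
  positive degree has, \'etale locally, a primitive with coefficients in
  $\cS^1$.
\item On every such space the de Rham cohomology sheaves are generated in
  degree one.
\end{enumerate}
If one asks only for primitives with coefficients in $\cS$, the Tate
conjecture still follows (Theorem~\ref{tate}). We also locate the
difficulty. Let $s(x)$ be the transcendence degree over $\F_p$ of the
residue field of the valued field attached to a point $x$. We prove, with no
hypothesis, that the whole complex~\eqref{complex} is exact in all positive
degrees at every point with $s(x)\le1$ (Theorem~\ref{small}). On a surface
this leaves only the divisorial points. Finally, \'etale covers cannot be
avoided: Besser's complex is not exact at the two-forms, even Zariski
locally (Remark~\ref{zariski}).

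Several of the ingredients have a history. The use of weights on the
unipotent fundamental group is due to Morgan~\cite{Mor78} in Hodge theory
and to Chiarellotto~\cite{Chi98} in rigid cohomology, and it is the basis
of~\cite{Bes02}. That the Tate conjecture makes motives over a finite field
abelian is explained by Milne~\cite{Mil94}. The relation between the
conjectures of Tate and Beilinson and the cohomology of open varieties and
function fields was developed by Jannsen~\cite{Jan90},
Geisser~\cite{Gei98} and Kahn~\cite{Kah02}, and the two main arguments of
Section~\ref{sec:fields} are adapted from theirs. Our local analysis follows
the pattern of~\cite{Ber07} and rests on Temkin's
uniformization~\cite{Tem17}. What appears to be new is the connection of
these conjectures with $p$-adic integration, in either direction.

We should be clear about what is not proved. We do not settle Berkovich's
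question. Moreover, at points with $s(x)\ge2$ we deduce from (1) the
existence of primitives only for analytic forms, and not for forms with
arbitrary coefficients in $\cS$. The passage from (2) or (3) to (1), and the
second part of Theorem~\ref{tate}, use the Tate conjecture for abelian
varieties over finite fields. By Milne~\cite{Mil99} this follows from the
Hodge conjecture for CM abelian varieties, proved in the recent
preprint~\cite{OAI26}. Nothing else depends on that preprint. A proof of (1)
is claimed in~\cite{Sun26}; we have not confirmed it and treat (1) as open.

Notation: $K$ is a fixed finite extension of $\Q_p$ and $L$ is a variable
finite extension of $K$, with ring of integers $\cO_L$. Both are embedded in
$\Qb$, whose residue field is $\F$. Analytic spaces are those of Berkovich.
In particular, smooth spaces and \'etale morphisms have no boundary, and the
\'etale morphisms of rigid geometry are called quasi-\'etale. A subscript
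$\xb$ denotes the stalk of an \'etale sheaf at a geometric point above $x$.

\section{Unipotent connections}\label{sec:connections}

Throughout, $\cY$ denotes a smooth affine $\cO_L$-scheme whose special fiber
$Y$ is geometrically connected over the residue field $\kappa=\F_q$. The
generic fiber $\cY_\eta$ of its $p$-adic completion is an affinoid domain in
the smooth space $\cY_L^{\an}$.

A \emph{box} is a product $P$ of closed discs $\{|u_j|\le c_j\}$ and closed
annuli $\{a_j\le|t_j|\le b_j\}$, with radii in $|L^\times|$. The empty
product is allowed. A point of $P$ is \emph{interior} if it satisfies all the
inequalities strictly. Let $A(\cY,P)$ be the ring of analytic functions
defined on some neighborhood of $\cY_\eta\times P$ in the product of
$\cY_L^{\an}$ with an affine space. It is a dagger algebra in the sense
of~\cite{GK00}.

When $P$ is a point we get the Monsky--Washnitzer algebra $A=A(\cY)$. Its
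de Rham cohomology $H^i(A)$ is the rigid cohomology of $Y$. It is finite
dimensional, and a homomorphism between two such algebras induces the map
attached to its reduction~\cite{Bth97}. The $q$-power Frobenius of $Y$ lifts
to an $L$-linear endomorphism $\phi$ of $A$. Its eigenvalues on $H^i(A)$ are
Weil numbers with weights between $i$ and $2i$~\cite{Chi98}. We write
$H^i(A)_w$ for the summand of weight $w$.

\begin{lemma}\label{kunneth}
  Let $t_1,\ldots,t_m$ be the coordinates on the annuli of $P$. The
  inclusion
  \begin{equation*}
    \Omega_A^\bullet\otimes_L{\textstyle\bigwedge^\bullet}
    (\dlog t_1,\ldots,\dlog t_m)\to\Omega^\bullet_{A(\cY,P)}
  \end{equation*}
  is a quasi-isomorphism.
\end{lemma}
\begin{proof}
Remove one coordinate $t$ of $P$ at a time. Expand forms in powers of $t$ and
integrate the terms $t^n\dlog t$ with $n\ne0$. A given form converges on a
strictly larger disc or annulus, and $|1/n|$ grows at most linearly, so the
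resulting series is again overconvergent. This gives a homotopy between the
identity and the projection to the terms with $n=0$.
\end{proof}

In the next definition and lemma, $R$ is either a smooth dagger algebra or a
stalk of the structure sheaf of a smooth space. For a module $N$ with an
integrable connection, $H^i(N)$ is the cohomology of
$N\otimes_R\Omega_R^\bullet$.

\begin{definition}\label{unipotent}
  A \emph{unipotent connection} over $R$ is a free module $E$ with an
  integrable connection and a basis $e_0,\ldots,e_m$ such that
  $\nabla e_j\in\bigoplus_{h<j}e_h\Omega_R^1$. We embed $R$ in $E$ by
  $1\mapsto e_0$.
\end{definition}

\begin{lemma}\label{extend}
  Suppose that $H^1(N)=0$ and that $n_0\in N$ is horizontal. For every
  unipotent connection $E$ there is a horizontal map $\psi:E\to N$ with
  $\psi(e_0)=n_0$.
\end{lemma}
\begin{proof}
Once $\psi$ is defined and horizontal on the span of $e_0,\ldots,e_{j-1}$,
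the form $\psi(\nabla e_j)$ is closed. Take for $\psi(e_j)$ a primitive of
it.
\end{proof}

We now construct unipotent connections $E_0\subset E_1\subset\cdots$ over
$A$. Put $E_0=A$. Given $E_n$, put $V_{n+1}=H^1(E_n)$ and choose a linear map
$\sigma$ sending each class in $V_{n+1}$ to a closed form representing it.
Let $E_{n+1}=E_n\oplus(V_{n+1}\otimes_LA)$, with
$\nabla(v\otimes1)=\sigma(v)$. We have an exact sequence of connections
\begin{equation}\label{universal}
  0\to E_n\to E_{n+1}\to V_{n+1}\otimes_LA\to0\;,
\end{equation}
and the map $H^1(E_n)\to H^1(E_{n+1})$ is zero. Hence the union $E_\infty$
satisfies $H^1(E_\infty)=0$.

\begin{proposition}\label{weights}
  Let $c\in H^i(A)_i$ with $i\ge1$. If $c$ maps to $0$ in $H^i(E)$ for some
  unipotent connection $E$, then
  $c\in H^1(A)_1\cdot H^{i-1}(A)_{i-1}$.
\end{proposition}
\begin{proof}
We first extend $\Phi=\phi$ from $E_0$ to a $\phi$-semilinear horizontal
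endomorphism of each $E_n$. If $\Phi$ is defined on $E_n$, it acts on
$V_{n+1}$, and there is a linear map $e:V_{n+1}\to E_n$ with
$\Phi\sigma(v)-\sigma(\Phi v)=\nabla e(v)$. The formula
$\Phi(v\otimes1)=\Phi v\otimes1+e(v)$ gives the extension to $E_{n+1}$. The
cohomology sequence of~\eqref{universal} is then equivariant.

This sequence embeds $V_{n+2}$ in $V_{n+1}\otimes H^1(A)$. By induction
$V_n$ has weights at least $n$. The same sequence shows that the kernel of
\begin{equation*}
  H^i(E_n)\to H^i(E_{n+1})
\end{equation*}
is a quotient of $V_{n+1}\otimes H^{i-1}(A)$, so its weights are at least
$n+i$. For $n\ge1$ the map is therefore injective in weight $i$.

By Lemma~\ref{extend} there is a horizontal map $E\to E_\infty$ which is the
identity on $A$. So $c$ vanishes in some $H^i(E_n)$, and hence already in
$H^i(E_1)$. The kernel of $H^i(A)\to H^i(E_1)$ is the image of the product
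map on $H^1(A)\otimes H^{i-1}(A)$. It remains to take the part of weight $i$.
\end{proof}

When $Y$ is at most a curve, on the other hand, all classes can be killed.

\begin{proposition}\label{acyclic}
  Suppose that $\dim Y\le1$ and let $R=A(\cY,P)$. Let $E$ be a unipotent
  connection over $R$ and let $\theta\in E\otimes\Omega_R^i$ be closed, with
  $i\ge1$. There is a unipotent connection $E'$ over $R$ such that
  $\theta\otimes1$ is exact in $E\otimes E'\otimes\Omega_R^\bullet$.
\end{proposition}
\begin{proof}
Let $N=(R\otimes_AE_\infty)[y_1,\ldots,y_m]$ with $\nabla y_j=\dlog t_j$. It
is an increasing union of unipotent connections with $e_0=1$. Consider the
inclusion
\begin{equation*}
  (E_\infty\otimes\Omega_A^\bullet)\otimes_L
  \bigl(L[y_1,\ldots,y_m]\otimes{\textstyle\bigwedge^\bullet}
  (\dlog t_1,\ldots,\dlog t_m)\bigr)\to N\otimes\Omega_R^\bullet\;.
\end{equation*}
Filtering by the $E_n$ and by the degree in the $y_j$, we see from
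Lemma~\ref{kunneth} that it is a quasi-isomorphism. The first factor on the
left has no cohomology in positive degrees, because $H^1(E_\infty)=0$ and
$\dim Y\le1$. Neither has the second, which is the de Rham complex of a
polynomial ring. Thus $H^i(N)=0$. Since $E\otimes N$ is a successive
extension of copies of $N$, also $H^i(E\otimes N)=0$. A primitive of
$\theta\otimes1$ involves only one term $E'$ of the union.
\end{proof}

\section{\'Etale neighborhoods}\label{sec:local}

The goal of this section is to show that the rings $A(\cY,P)$ account for
all germs of functions on smooth spaces.

\begin{proposition}\label{structure}
  Let $x$ be a point of a smooth $K$-analytic space $X$ and let $D\subset X$
  be a strictly analytic domain containing $x$. There exist $L$, $\cY$, a box
  $P$, an \'etale morphism $f$ from an open neighborhood of
  $\cY_\eta\times P$ to $X$, and a point $v\in\cY_\eta\times P$ such that
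  \begin{enumerate}
  \item $f(v)=x$ and $f(\cY_\eta\times P)\subset D$;
  \item the projection of $v$ to $\cY_\eta$ reduces to the generic point of
    $Y$, and its projection to $P$ is interior.
  \end{enumerate}
  In particular, $\dim Y\le s(x)$.
\end{proposition}
\begin{proof}
Choose a strictly affinoid neighborhood $W$ of $x$, a strictly affinoid
Weierstrass domain $W_0\ni x$ contained in the interior of $W$, and a
strictly affinoid domain $W_1\ni x$ contained in $W_0\cap D$. We first
construct a quasi-\'etale map $\cY_\eta\times P\to W_1$, and then extend it
to a neighborhood.

By~\cite[Theorem 3.4.1]{Tem17} there are a finite extension $L$ and a
strictly semistable formal $\cO_L$-scheme $\fV$ with a surjective
quasi-\'etale map $\fV_\eta\to W_1$. Choose $v\in\fV_\eta$ above $x$ and let
$\xi$ be its reduction. After shrinking $\fV$ around $\xi$ there is a smooth
morphism
\begin{equation*}
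  \fV\to\fS=\spf\cO_L\langle t_0,\ldots,t_m\rangle/(t_0\cdots t_m-\pi)\;,
  \qquad \pi\ne0\;.
\end{equation*}
A coordinate that is invertible at $\xi$ can be absorbed into another one. So
we may assume that $\xi$ maps to the point $o$ where all the $t_j$ vanish,
or, if $m=0$, to the unique point $o$ of $\fS$.

Let $Z$ be the fiber of $\fV$ over $o$, which is smooth, and let $Y$ be the
closure of $\xi$ in $Z$. After shrinking again, $Y$ is smooth and affine, and
there are functions $u_1,\ldots,u_e,w_1,\ldots,w_d$ on $\fV$ which restrict
to \'etale coordinates on $Z$ with $Y=\{u_1=\cdots=u_e=0\}$. We may also
assume that the \'etale map $w:Y\to\Aff^d$ lifts to an \'etale map
$\cY\to\Aff^d_{\cO_L}$. The formal schemes $\fV$ and
$\fS\times\hat{\Aff}^e\times\hat{\cY}$ are both \'etale over
$\fS\times\hat{\Aff}^e\times\hat{\Aff}^d$ along $Y$, and in both the inverse
image of $\{o\}\times\{0\}\times\Aff^d$ is $Y$. Their completions along $Y$
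are therefore isomorphic, and so the tube of $Y$ in $\fV_\eta$ is
\begin{equation*}
  \cY_\eta\times
  \bigl\{|t_1|,\ldots,|t_m|<1,\ |t_1\cdots t_m|>|\pi|\bigr\}\times
  \bigl\{|u_1|,\ldots,|u_e|<1\bigr\}\;,
\end{equation*}
where the middle factor is omitted if $m=0$. This tube contains $v$. The
product of its last two factors is defined by strict inequalities on absolute
values. After enlarging $L$, it contains a box $P$ having the projection of
$v$ as an interior point. Enlarging $L$ further and passing to a component,
we make $Y$ geometrically connected. We now have a quasi-\'etale map from
$V=\cY_\eta\times P$ to $W_1$, and a point $v$ satisfying (2).

As $V\to W_0$ is a quasi-\'etale map of affinoids, there is a presentation
\begin{equation*}
  \cO(V)=\cO(W_0)\langle z_1,\ldots,z_n\rangle/(g_1,\ldots,g_n)
\end{equation*}
with invertible Jacobian, and a small perturbation of the $g_j$ does not
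change the algebra~\cite[Proposition 1.7.1 and its proof]{Hub96}. So we may
take the $g_j$ in $\cO(W)[z_1,\ldots,z_n]$. The locus in
$\operatorname{Int}(W)\times\Aff^n$ where the $g_j$ vanish and the Jacobian
does not is a space $X'$, \'etale over $X$, in which $V$ is an affinoid
domain. The functions defined near $V$ in $X'$ form a dagger algebra $B$ with
completion $\cO(V)$.

The dagger algebra $A(\cY,P)$ has the same completion. An isomorphism between
the completions of two dagger algebras can be approximated arbitrarily well
by an isomorphism of the dagger algebras themselves
(\cite[\S1]{GK00}, see also~\cite[\S3]{Vez18}). An isomorphism
$B\cong A(\cY,P)$ identifies a neighborhood of $\cY_\eta\times P$ with a
neighborhood of $V$ in $X'$, and carries $\cY_\eta\times P$ onto $V$. Let $f$
be its composition with $X'\to X$, and transport $v$ accordingly. Then (1)
holds. Condition (2) is preserved if the approximation is close enough on the
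coordinates of $P$ and on a set of generators of $\cO(\cY)$.

Finally, the function field of $Y$ embeds in the residue field at $v$, which
is algebraic over the residue field at $x$. This gives $\dim Y\le s(x)$.
\end{proof}

\begin{corollary}\label{gauss}
  Let $x\in\cY_\eta$ reduce to the generic point of $Y$, and let
  $g:X'\to\cY_L^{\an}$ be an \'etale morphism whose image contains $x$.
  There exist $\cY'$, over a finite extension of $L$, and a morphism $f$ from
  a neighborhood of $\cY'_\eta$ to $X'$, such that $gf$ maps $\cY'_\eta$
  into $\cY_\eta$ and reduces to a dominant, generically finite morphism
  $Y'\to Y$.
\end{corollary}
\begin{proof}
Apply the proposition to a point of $X'$ above $x$, with
$D=g^{-1}(\cY_\eta)$. We get $\cY'$, $P$ and $v$, with
$\dim Y'+\dim P=\dim Y$. Let $h$ be a function of norm at most $1$ on
$\cY'_\eta\times P$, and expand it in the coordinates of $P$. Since $v$ is
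interior to $P$, all terms except the constant one have absolute value less
than $1$ at $v$. So the residue class of $h(v)$ lies in the function field of
$Y'$. Applying this to the functions coming from $\cO(\cY)$, we embed the
function field of $Y$ in that of $Y'$. Hence $\dim Y'=\dim Y$, the box is a
point, and the corollary follows.
\end{proof}

\section{The cohomology of function fields}\label{sec:fields}

For a smooth variety $Y$ over a finite field $\kappa=\F_q$ we now write
$H^i(Y)$ for its rigid cohomology with scalars extended to $\Qb$. This is a
mixed Weil cohomology, so it extends to Voevodsky's category of geometric
motives with rational coefficients~\cite{CD12}. In particular it has cycle
classes, Gysin sequences, an action of finite correspondences and a coniveau
spectral sequence, all compatible with their counterparts in motivic
cohomology~\cite{Deg12}. For projective $Y$ it is crystalline cohomology, and
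Frobenius has the same characteristic polynomial as on $\ell$-adic
cohomology~\cite{KM74}.

The space $H^i(Y)$ does not change when $\kappa$ is enlarged, so it makes
sense for varieties over $\F$. Let $H^i(Y)^{(j)}$ be the sum of the
generalized eigenspaces of Frobenius for the eigenvalues which are $q^j$
times a root of unity. For a finitely generated extension $F$ of $\F$, let
$H^i(F)$ be the direct limit of the $H^i(Y)$ over the smooth models $Y$ of
$F$. For an algebraic closure $\Fb$, let $H^i(\Fb)$ be the direct limit of the
$H^i(F')$ over the finite extensions $F'\subset\Fb$ of $F$.

The conjectures of Tate and of Beilinson for a smooth projective variety $Y$
over $\kappa$ are the following statements.
\begin{itemize}
\item[(T)] For every $r$, the rank of the group of cycles of codimension $r$
  modulo numerical equivalence is the order of the pole of $\zeta(Y,s)$ at
  $s=r$.
\item[(B)] Every numerically trivial cycle on $Y$ is torsion in the Chow
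  group.
\end{itemize}
The goal of this section is the following theorem.

\begin{theorem}\label{algebraic}
  The following are equivalent.
  \begin{enumerate}
  \item Statements \textup{(T)} and \textup{(B)} hold for all smooth
    projective varieties over finite fields of characteristic $p$.
  \item Statement \textup{(T)} holds for abelian varieties over these
    fields, and for every finitely generated extension $F$ of $\F$ the
    algebra $H^\bullet(\Fb)$ is generated by $H^1(\Fb)$.
  \end{enumerate}
\end{theorem}

We begin by recalling the cohomological form of the two conjectures. Let
$\cl^r$ be the cycle map from $\CH^r(Y)\otimes\Qb$ to the generalized
$q^r$-eigenspace in $H^{2r}(Y)$.

\begin{lemma}\label{cyclemap}
  Let $Y$ be smooth and projective of dimension $d$ over $\kappa$. Statement
  \textup{(T)} holds in codimension $r$ if and only if $\cl^r$ and
  $\cl^{d-r}$ are surjective. Statements \textup{(T)} and \textup{(B)} both
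  hold if and only if all the $\cl^r$ are bijective.
\end{lemma}
\begin{proof}
The targets of $\cl^r$ and $\cl^{d-r}$ are dual, and their dimension is the
order of the pole. The rank in (T) is the rank of the intersection pairing,
which is computed through the two cycle maps. This proves the first claim.
When the maps are surjective, their kernels are spanned by the numerically
trivial cycles, which proves the second.
\end{proof}

These conditions hold over all finite extensions of $\kappa$ if and only if
the analogous conditions hold for the maps
$\CH^r(Y_\F)\otimes\Qb\to H^{2r}(Y)^{(r)}$. One passes to the limit in one
direction and takes Galois invariants in the other.

\begin{lemma}\label{fields}
  Let $F$ be finitely generated over $\F$.
  \begin{enumerate}
  \item If $F'/F$ is finite, then $H^i(F)\to H^i(F')$ is injective. It is
    bijective if $F'/F$ is purely inseparable.
  \item The space $H^1(F)^{(1)}$ is spanned by the classes $\dlog f$ with
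    $f\in F^\times$.
  \item If $F$ has a smooth projective model $Y$, with Albanese variety $J$,
    then $H^1(F)=H^1(J)\oplus H^1(F)^{(1)}$.
  \end{enumerate}
\end{lemma}
\begin{proof}
Restriction followed by transfer is multiplication by $[F':F]$, which gives
injectivity. In the inseparable case a power of Frobenius of a model of $F'$
factors through a model of $F$, and Frobenius is bijective on cohomology.

Suppose that $F$ has a smooth projective model $Y$. Then $H^1(Y)=H^1(J)$ has
weight $1$, and there is an exact sequence
\begin{equation*}
  0\to H^1(Y)\to H^1(F)\to\operatorname{Div}(Y)\otimes\Qb(-1)\to H^2(Y)\;.
\end{equation*}
This gives (3). The kernel of the last map is spanned by numerically trivial
divisors. Over $\F$ such a divisor has a principal multiple, and (2) follows
in this case. In general $F$ has a finite extension with a smooth projective
model~\cite{dJ96}, and (2) follows by taking transfers, since the transfer of
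$\dlog f$ is $\dlog$ of the norm of $f$.
\end{proof}

\begin{lemma}\label{vanishing}
  Let $i>j$ and assume \textup{(T)} in codimension $i-j$ for abelian
  varieties. If $c\in H^i(\Fb)^{(j)}$ lies in the subalgebra generated by
  $H^1(\Fb)$, then $c=0$.
\end{lemma}
\begin{proof}
After replacing $F$ by a finite extension, $c$ is a polynomial in classes of
$H^1(F)$, and $F$ has a smooth projective model $Y$ with Albanese variety
$J$. By Lemma~\ref{fields}, $c$ is a sum of products $a\cdot b$, where $a$ is
pulled back from some $H^m(J)$ and $b$ is a product of $i-m$ classes in
$H^1(F)^{(1)}$. Projecting to the relevant generalized eigenspace, we may
assume that $a$ comes from $H^m(J)^{(j-i+m)}$. This space is zero unless
$m=2(j-i+m)$, that is, unless $m=2(i-j)$. In that case it is spanned by
classes of cycles of codimension $i-j>0$. Their pullbacks to $Y$ are again
cycle classes of positive codimension, so they vanish in $H^m(F)$.
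\end{proof}

\begin{lemma}\label{coniveau}
  Let $Y$ be smooth and projective over $\F$. Let $F$ run over the function
  fields of its subvarieties.
  \begin{enumerate}
  \item If $H^{2j}(F)^{(j)}=0$ for all $F$ and $1\le j\le r$, then
    $H^{2r}(Y)^{(r)}$ is spanned by cycle classes.
  \item If $H^i(F)^{(j)}=0$ for all $F$ and all $i>j$, then
    $\CH^r(Y)\otimes\Qb\to H^{2r}(Y)^{(r)}$ is bijective for every $r$.
  \end{enumerate}
\end{lemma}
\begin{proof}
Passing to generalized eigenspaces is exact, so the coniveau spectral
sequence gives
\begin{equation*}
  E_1^{a,b}=\bigoplus_{\operatorname{codim}y=a}H^{b-a}(\F(y))^{(r-a)}
  \Longrightarrow H^{a+b}(Y)^{(r)}\;.
\end{equation*}
The weights of $H^i$ lie between $i$ and $2i$, so $E_1^{a,b}=0$ if $a>r$ or
$b<r$. Under the hypothesis of (1), the only nonzero term of total degree
$2r$ is $E_1^{r,r}$, the group of cycles of codimension $r$ tensored with
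$\Qb$.

Under the hypothesis of (2), the only nonzero row is $b=r$. Hence
$H^{2r}(Y)^{(r)}$ is the cokernel of $E_1^{r-1,r}\to E_1^{r,r}$. By
Lemma~\ref{fields}(2) the source is spanned by classes $\dlog f$, and the
differential sends $\dlog f$ to the divisor of $f$. So the cokernel is
$\CH^r(Y)\otimes\Qb$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{algebraic}]
Assume (2). By Lemma~\ref{vanishing} and Lemma~\ref{fields}(1) we have
$H^i(F)^{(j)}=0$ for all $F$ and all $i>j$. Statement (1) follows from
Lemmas~\ref{coniveau} and~\ref{cyclemap}.

Now assume (1). We work in the category of effective geometric motives over a
finite field $\kappa=\F_q$, with rational coefficients. Frobenius commutes
with finite correspondences over $\kappa$, so it acts naturally on the
cohomology of every motive. For motives $M$ and $N$ let $\Lambda(M,N)$ be the
generalized $1$-eigenspace of Frobenius in the space of degree preserving
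linear maps $H^\bullet(N)\to H^\bullet(M)$. We claim that the natural map
\begin{equation}\label{faithful}
  \Hom(M,N)\otimes\Qb\to\Lambda(M,N)
\end{equation}
is bijective. Both sides are cohomological in each variable, and by de Jong's
theorem the motives of smooth projective varieties generate the category as a
thick subcategory. So we may take $M=M(Y_1)$ and $N=M(Y_2)[n]$, with $Y_1$
and $Y_2$ smooth and projective and $Y_2$ of pure dimension $d$. Then
$\Hom(M,N)$ is the motivic cohomology group
$H^{2d+n}(Y_1\times Y_2,\Q(d))$, and $\Lambda(M,N)$ is the generalized
$q^d$-eigenspace in $H^{2d+n}(Y_1\times Y_2)$. For $n=0$ the claim is
Lemma~\ref{cyclemap}. For $n\ne0$ the right side vanishes by purity. The left
side always vanishes for $n>0$. It vanishes for $n<0$ by Geisser's theorem
that (T) and (B) imply the vanishing of the higher rational $K$-groups of
smooth projective varieties over finite fields~\cite{Gei98}. This proves the
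claim.

Let $c\in H^i(\Fb)$. By~\cite{dJ96} we may represent $c$ on a variety $Y$
over some $\kappa$ which is the complement of a strict normal crossings
divisor in a smooth projective variety. Enlarge $\kappa$ so that all
connected components of the strata are geometrically connected. We may assume
that $c$ is a generalized eigenvector of Frobenius, with eigenvalue
$\lambda$. By the Gysin sequences, $\lambda=q^{i-m}\mu$, where $0\le m\le i$
and $\mu$ is an eigenvalue on $H^m$ of a closed stratum. If $m=0$, then
$\mu=1$. Otherwise $\mu$ is an algebraic integer of weight $m$, so an $m$-th
root of $\mu$ is an algebraic integer of weight $1$. By the Honda--Tate
theorem~\cite{Tat71}, this root is an eigenvalue on $H^1$ of an abelian
variety $J$ over $\kappa$. In either case $\lambda$ is an eigenvalue on
$H^i(G)$, where
\begin{equation*}
  G=J^m\times\Gm^{\,i-m}\;.
\end{equation*}

It follows that $c$ is in the image of a rank one map belonging to
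$\Lambda(M(Y),M(G))$. By~\eqref{faithful} we get $c=\sum_k\gamma_k^*g_k$,
with $g_k\in H^i(G)$ and morphisms $\gamma_k:M(Y)\to M(G)$. The group of such
morphisms is the degree $0$ Nisnevich hypercohomology of $Y$ with values in
the Suslin complex of $G$~\cite[Lecture 14]{MVW06}. At the generic point of
$Y$ each $\gamma_k$ is therefore represented by a zero-cycle on $G$, with
rational coefficients, over the function field of $Y$. Over a finite extension
of this field, all these zero-cycles become combinations of rational points.
So on a smooth model $Y'$ of that extension, $c$ is a linear combination of
pullbacks of the $g_k$ along morphisms $Y'\to G$. Since $H^\bullet(G)$ is
generated by $H^1(G)$, this proves (2).
\end{proof}

\section{The Poincar\'e lemma}\label{sec:poincare}

Fix a branch of the $p$-adic logarithm with values in $K$, and let $\cS$ be
Berkovich's \'etale sheaf on a smooth $K$-analytic space $X$. From
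\cite[Theorem 1.6.1]{Ber07} we need only the following properties.
\begin{itemize}
\item[(S1)] $\cS$ is a commutative algebra containing $\cO$, with an
  integrable connection $d$ which extends the differential of $\cO$ and
  satisfies the Leibniz rule.
\item[(S2)] Closed sections of $\cS\otimes\Omega^1$ are locally exact.
\item[(S3)] $\cS=\bigcup_n\cS^n$, where $\cS^0=\cO$ and $\cS^{n+1}$ is the
  $\cO$-module generated by the local sections $f$ with
  $df\in\cS^n\otimes\Omega^1$.
\end{itemize}
Thus a closed analytic one-form has local primitives in $\cS^1$. Let $\cH^i$
be the $i$-th cohomology sheaf, for the \'etale topology, of the analytic
de Rham complex of $X$.

\begin{theorem}\label{main}
  The following are equivalent.
  \begin{enumerate}
  \item Statements \textup{(T)} and \textup{(B)} hold for all smooth
    projective varieties over finite fields of characteristic $p$.
  \item On every smooth $K$-analytic space and for every $i\ge1$, every
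    closed analytic $i$-form is \'etale locally the differential of a section
    of $\cS^1\otimes\Omega^{i-1}$.
  \item On every smooth $K$-analytic space the $\cH^0$-algebra $\cH^\bullet$
    is generated by $\cH^1$.
  \end{enumerate}
\end{theorem}

\begin{theorem}\label{small}
  Let $x$ be a point of a smooth $K$-analytic space with $s(x)\le1$. Then the
  complex $(\cS\otimes\Omega^\bullet)_{\xb}$ is exact in all positive
  degrees.
\end{theorem}

Both proofs use the following link with Section~\ref{sec:connections}.

\begin{lemma}\label{free}
  Every finite subset of $\cS_{\xb}$ is contained in a submodule which is a
  unipotent connection over $\cO_{\xb}$, with $e_0=1$. If the subset lies in
  $\cS^1_{\xb}$, the basis can be chosen with $de_j\in\Omega^1_{\xb}$ for all
  $j$.
\end{lemma}
\begin{proof}
Choose local coordinates, with dual derivations
$\partial_1,\ldots,\partial_n$. We first show that a nonzero ideal
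$I\subset\cO_{\xb}$ stable under them is the unit ideal. A nonzero $a\in I$
is defined on a connected strictly affinoid domain $W$ which is a neighborhood
in a space \'etale over $X$. The Taylor series of $a$ at each maximal ideal of
$\cO(W)$ is nonzero. So the iterated derivatives of $a$ generate the unit
ideal of $\cO(W)$, and $1\in I$.

By (S3) the given subset lies in the span of a finite list
$e_0=1,e_1,\ldots,e_m$ such that $de_j\in M_{j-1}\otimes\Omega^1$, where
$M_{j-1}$ is the span of $e_0,\ldots,e_{j-1}$. In the case of $\cS^1$ we can
take $de_j\in\Omega^1_{\xb}$. The ideal $\{a:ae_j\in M_{j-1}\}$ is stable
under the derivations. If it is the unit ideal, delete $e_j$ from the list.
For the remaining $e_j$ it is zero, so they are linearly independent.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{small}]
Let $\theta$ be a closed element of $(\cS\otimes\Omega^i)_{\xb}$, with
$i\ge1$. By Lemma~\ref{free} it is a closed element of $E\otimes\Omega^i$ for
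a unipotent connection $E\subset\cS_{\xb}$. The connection matrix of $E$ and
the coordinates of $\theta$ are finitely many germs, subject to finitely many
identities. After replacing $X$ by an \'etale neighborhood, which does not
change $s(x)$, they are defined on $X$ and satisfy the identities there.

By Proposition~\ref{structure} the map from $\cO(X)$ to $\cO_{\xb}$ factors,
compatibly with differentials, through a ring $R=A(\cY,P)$ with
$\dim Y\le1$. By Proposition~\ref{acyclic} there are a unipotent connection
$E'$ over $R$ and a form $\eta\in E\otimes E'\otimes\Omega_R^{i-1}$ with
$\nabla\eta=\theta\otimes1$. By (S2) and Lemma~\ref{extend} there is a
horizontal map $E'\to\cS_{\xb}$ sending $1$ to $1$. Multiplication in $\cS$
then gives a horizontal map $E\otimes E'\to\cS_{\xb}$, and the image of
$\eta$ is a primitive of $\theta$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
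We first compare (2) and (3) on a stalk. If (3) holds, a closed $i$-form is
$\omega=d\eta+\sum\alpha_j\wedge\beta_j$, with the $\alpha_j$ closed
one-forms and the $\beta_j$ closed. Writing $\alpha_j=df_j$ with
$f_j\in\cS^1$, we get the primitive $\eta+\sum f_j\beta_j$.

Conversely, assume (2). By Lemma~\ref{free} we can write
$\omega=d(\eta+\sum e_j\beta_j)$, where $1,e_1,\ldots,e_m$ are linearly
independent over $\cO_{\xb}$ and the closed forms $\alpha_j=de_j$ are
analytic. Comparing coefficients gives $d\beta_j=0$ and
$\omega=d\eta+\sum\alpha_j\wedge\beta_j$. So $\cH^i=\cH^1\cdot\cH^{i-1}$, and
(3) follows by induction on $i$.

Next we show that (3) holds if and only if all the algebras $H^\bullet(\Fb)$
are generated in degree one. Assume (3). The space $H^i(F)$ is spanned by
classes of closed forms $\omega\in\Omega^i_{A(\cY)}$, where $\cY$ lifts a
smooth affine model of $F$. Such a form is defined and closed near the point
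$x\in\cY_\eta$ reducing to the generic point. On an \'etale neighborhood $X'$
of $x$ it is the sum of an exact form and of products of closed one-forms.
By Corollary~\ref{gauss} we can pull this identity back to an algebra
$A(\cY')$, with $Y'\to Y$ dominant and generically finite. Hence the class of
$\omega$ in $H^i(\Fb)$ is a polynomial in classes of degree one.

For the converse, let $\omega$ be a closed form on a smooth space $X$ and let
$x\in X$. Take $\cY$, $P$, $f$ and $v$ as in Proposition~\ref{structure}. By
Lemma~\ref{kunneth}, $f^*\omega$ differs by an exact form from a sum of
products of forms $\dlog t_j$ with closed forms
$\beta_k\in\Omega^\bullet_{A(\cY)}$. By hypothesis the classes of the
$\beta_k$ become polynomials in classes of degree one over a finite extension
of the function field of $Y$. By Lemma~\ref{fields}(1) the extension may be
taken separable. So, after enlarging $L$, this happens on an affine variety
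$Y'$ which is \'etale over $Y$. The polynomials can be taken with coefficients
in $L$, since the condition is linear. After shrinking $Y'$, the map to $Y$
lifts to an \'etale map $\cY'\to\cY$. As $v$ lies above the generic point of
$Y$, it lifts to a point of $\cY'_\eta\times P$. A small neighborhood of this
point is an \'etale neighborhood of $x$ on which $\omega$ is the sum of an
exact form and of products of closed one-forms. This proves (3).

By Theorem~\ref{algebraic}, statement (1) is therefore equivalent to the
conjunction of (3) with (T) for abelian varieties over finite fields. The
latter holds by~\cite{OAI26} and~\cite{Mil99}. (These give the $\ell$-adic
form of the conjecture, which for abelian varieties is equivalent to (T)
by~\cite[Theorem 2.9]{Tat94}, because Frobenius acts semisimply.)
\end{proof}

\section{Application: the conjecture of Birch and Swinnerton-Dyer}

Theorem~\ref{main} concerns primitives in the first step of the filtration of
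$\cS$. One might hope that longer iterated integrals would give a Poincar\'e
lemma more cheaply. The weight argument of Section~\ref{sec:connections}
shows that any such lemma would still prove the Tate conjecture.

\begin{theorem}\label{tate}\leavevmode
  \begin{enumerate}
  \item Suppose that on every smooth $K$-analytic surface every analytic
    two-form has, \'etale locally, a primitive in $\cS\otimes\Omega^1$. Then
    \textup{(T)} holds for all smooth projective surfaces over finite fields
    of characteristic $p$.
  \item Suppose that on every smooth $K$-analytic space every closed analytic
    form of positive degree is \'etale locally exact in
    $\cS\otimes\Omega^\bullet$. Then \textup{(T)} holds for all smooth
    projective varieties over finite fields of characteristic $p$.
  \end{enumerate}
\end{theorem}

\begin{corollary}\label{bsd}
  If the complex~\eqref{complex} is exact at the two-forms on smooth
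  $K$-analytic surfaces, then every abelian variety over a global field of
  characteristic $p$ has finite Tate--Shafarevich group and satisfies the
  conjecture of Birch and Swinnerton-Dyer.
\end{corollary}
\begin{proof}
By the first part of the theorem and~\cite{Tat66b}, the $\ell$-primary part of
the Brauer group of a smooth projective surface over a finite field is finite
for $\ell\ne p$. Hence so is the $\ell$-primary part of the Tate--Shafarevich
group of the Jacobian of a curve with a rational point over a global function
field~\cite[\S4]{Gro68}. Every abelian variety over such a field is an isogeny
factor of one of these Jacobians. Finiteness of one primary part implies the
full conjecture, by Kato and Trihan~\cite{KT03}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{tate}]
Let $\omega\in\Omega^i_{A(\cY)}$ be a closed form whose class has weight $i$,
and let $x\in\cY_\eta$ reduce to the generic point of $Y$. Suppose that
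$\omega$ has a primitive in $(\cS\otimes\Omega^{i-1})_{\xb}$. By
Lemma~\ref{free}, $\omega$ is exact with coefficients in a unipotent
connection over $\cO_{\xb}$. The connection and the primitive are defined on
an \'etale neighborhood of $x$. By Corollary~\ref{gauss} we can pull them back
to an algebra $A'=A(\cY')$, with $Y'\to Y$ dominant and generically finite.
The class of $\omega$ in $H^i(A')$ still has weight $i$, so by
Proposition~\ref{weights} it belongs to $H^1(A')_1\cdot H^{i-1}(A')_{i-1}$.

Under the hypothesis of (2), induction on $i$ now shows that the weight $i$
part of every $H^i(\Fb)$ is generated by classes of degree one. This part
contains $H^{2j}(\Fb)^{(j)}$ when $i=2j$. By Lemma~\ref{vanishing} and the
Tate conjecture for abelian varieties, $H^{2j}(\Fb)^{(j)}=0$ for all $j\ge1$.
Lemmas~\ref{fields}(1), \ref{coniveau}(1) and~\ref{cyclemap} give (T).

Under the hypothesis of (1), the same argument applies with $i=2$ and $j=1$
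to fields $F$ of transcendence degree $2$. Here Lemma~\ref{vanishing} needs
only Tate's theorem on divisors on abelian varieties~\cite{Tat66a}. For
smaller transcendence degree $H^2(F)=0$. So $\cl^1$ is surjective for every
surface, and (T) follows from Lemma~\ref{cyclemap}.
\end{proof}

\begin{remark}\label{zariski}
Without \'etale covers the Poincar\'e lemma is false in degree two. Let
$\bar Y$ be a smooth projective surface with $H^1(\bar Y)=0$, and suppose that
there is a class $c\in H^2(\bar Y)$ outside the span of the divisor classes. A
K3 surface of finite height is an example. On every nonempty affine open
$Y\subset\bar Y$ the class $c$ is nonzero and has weight $2$, while $H^1(Y)$
has no part of weight $1$. By Proposition~\ref{weights}, $c$ does not vanish
in any unipotent connection over $A(\cY)$.

Besser's Coleman functions on an affine rigid triple satisfy the analogue of
(S3), by~\cite[Proposition 5.3]{Bes02}, and the proof of Lemma~\ref{free}
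applies over $A(\cY)$. His ground field has residue field $\F$, but this
extension of scalars does not affect the proof of Proposition~\ref{weights}.
So a two-form representing $c$ has no Coleman primitive on any Zariski open
set, and \cite[Theorem 4.15]{Bes02} does not extend to two-forms.
\end{remark}

\end{document}
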